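\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\real}{{\mathbb R}}
\newcommand{\cnum}{{\mathbb C}}
\newcommand{\proj}{{\mathbb P}}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline{\del}}
\newcommand{\Omegabar}{\overline{\Omega}}
\newcommand{\Ubar}{\overline{U}}
\newcommand{\pf}{{\bf Proof}\hspace{.1in}}
\newcommand{\qed}{\mbox{\rule{1.2mm}{3mm}}}
\def\Re{\mathop{\rm Re}\nolimits}
\def\Vol{\mathop{\rm Vol}\nolimits}
\def\Ric{\mathop{\rm Ric}\nolimits}
\def\ent{\mathop{\rm ent}\nolimits}
\def\divg{\mathop{\rm div}\nolimits}
\def\cof{\mathop{\rm cof}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}

\begin{document}

\title{Toda-like harmonic bundles, the Fence conjecture\\
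and the Hilbert volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compare the affine sphere over a convex domain
with the most symmetric solutions of its structure equation.
In dimension two, these are the Toda-like harmonic bundles of rank three
whose Stokes data are regular polygons.
Seen from a zero of order $k$ of the cubic differential,
the boundary of any convex domain turns out to lie
in the annulus with radii $\cos(\pi/(k+3))^{\pm 1/2}$,
and this is sharp.
As a consequence, we prove the Fence conjecture of Dumas and Wolf.
Next, in any dimension, we compare with the hyperboloid,
and we show that the Hilbert volume form
dominates the Blaschke volume form.
It follows that, among the convex projective structures
on a closed hyperbolic manifold,
the hyperbolic ones, and only those, have the least Hilbert volume.
\end{abstract}

\section{Introduction}

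By a theorem of S.-Y. Cheng and S.-T. Yau,
a properly convex domain $\Omega\subset\real\proj^2$
carries a canonical complete metric $h$, the Blaschke metric,
and a holomorphic cubic differential $q$, the Pick differential.
If $h=e^{2\psi}|dz|^2$ and $q=q(z)\,dz^3$, they satisfy
\begin{equation}
\label{eq;toda}
 4\,\delbar_z\del_z\psi-e^{2\psi}+|q(z)|^2e^{-4\psi}=0.
\end{equation}
This is the Toda lattice with opposite sign in rank three.
Equivalently, it is the Hitchin equation
for a cyclic Higgs bundle \cite{Labourie}, \cite{Loftin}.

Dumas and Wolf \cite{DW} proved that
convex polygons with $d+3$ vertices
correspond to polynomials $q$ of degree $d$ on $\cnum$.
Thus, such a polygon has $d$ distinguished interior points,
counted with multiplicity, called the Pick zeros.
They are defined through a nonlinear differential equation,
and no formula for them is known.
The diagonals joining each vertex to its second neighbours
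enclose a smaller polygon, whose boundary is called the fence.
The {\em Fence conjecture} \cite[\S9]{DW} asserts that
the Pick zeros always lie within the fence.
The correspondence of \cite{DW} has been studied numerically
and carried over to other groups
(\cite{Neitzke}, \cite{DN}, \cite{TW}, \cite{Evans}),
but we know of no progress on the conjecture.
We shall prove it.

\begin{thm}
\label{thm;fence}
Let $P$ be a convex polygon with at least five vertices.
Then, no Pick zero of $P$ lies in a closed triangle
spanned by three consecutive vertices.
The only Pick zero of a quadrilateral
is the intersection of its diagonals.
\end{thm}

It is a consequence of a sharp estimate for arbitrary convex domains.
Each point $p\in\Omega$ determines an affine chart,
with a Euclidean structure and with origin $p$,
which we call a normal chart (\S\ref{subsection;normal}).
For $N\geq 3$, we set $r_N:=\sqrt{\cos(\pi/N)}$.

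\begin{thm}
\label{thm;annulus}
Let $\Omega\subset\real\proj^2$ be a properly convex domain.
Suppose that $q$ vanishes at $p$ to order at least $k\geq 0$,
and put $N:=k+3$.
In a normal chart at $p$, one of the following holds.
\begin{itemize}
\item
 $\Omega$ is a regular $N$-gon centered at $0$,
 with inradius $r_N$ and circumradius $r_N^{-1}$.
\item
 $\{|x|\leq r_N\}\subset\Omega$ and
 $\Omegabar\subset\{|x|<r_N^{-1}\}$.
\end{itemize}
\end{thm}

The symmetric solutions that we use appear in the work of T. Mochizuki \cite{Mochizuki}
on the Toda lattice with opposite sign.
There, the uniqueness of a harmonic metric forces it
to share the symmetries of the Higgs bundle.
For the Toda-like harmonic bundles, to which $q=z^kdz^3$ belongs,
this yields a cyclic symmetry which pins down the Stokes data,
homogeneity under a circle action,
and, for suitable weights, self-duality.
We use these bundles as barriers for all the other solutions.
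In rank three the Stokes data is the polygon itself.
The cyclic symmetry makes it regular,
and the self-duality determines its size.
The circle action produces a circle of such polygons,
and every one of them osculates $\Omega$ at $p$
to so high an order that its boundary has to cross $\del\Omega$
at least $2N$ times.
A convex curve can do so in only one way.

\begin{rem}
To count nodal arcs of the difference of two solutions
is a classical method, which goes back to H. Lewy and H. Hopf.
The closest precedent that we know is
the comparison of a minimal graph with Scherk's surface,
due to Finn and Osserman {\rm\cite{FO}}.
For affine spheres, Benoist and Hulin {\rm\cite{BH}}
compared the Blaschke metric with the shape of the domain
by a compactness argument, which gives no explicit constants.
\end{rem}

As $N\to\infty$, the barriers tend to the disc,
whose affine sphere is the hyperboloid.
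This last barrier exists in every dimension,
and comparison with it answers a question on volume.
A convex projective manifold $M=\Omega/\Gamma$
has the Hilbert metric.
Its Busemann volume $\Vol_H(M)$ is called the Hilbert volume
(see \cite{Marquis} for a survey).
If $M$ is hyperbolic, it is the usual volume.
The question is whether a non-hyperbolic convex projective structure
can have smaller volume than a hyperbolic one.
For closed surfaces, the bound of Colbois, Vernicos and Verovic \cite{CVV}
on ideal triangles gives $\Vol_H(M)\geq \pi^3|\chi(M)|/12$,
and Adeboye and Cooper \cite{AC} gave bounds
in terms of Fock-Goncharov coordinates.
In dimension $n\geq 3$, Adeboye, Bray and Constantine \cite{ABC}
bounded the ratio of the Hilbert volume to the hyperbolic volume
from below by a constant depending on $n$.
We prove that the best constant is $1$.

\begin{thm}
\label{thm;volume}
Let $M=\Omega/\Gamma$ be a closed convex projective manifold
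of dimension $n\geq 2$,
which is homotopy equivalent to a closed hyperbolic manifold $M_0$.
Then, $\Vol_H(M)\geq\Vol(M_0)$.
Equality holds if and only if $\Omega$ is an ellipsoid.
\end{thm}

The new point is a pointwise inequality:
on every properly convex domain, the Hilbert volume form is
at least the Blaschke volume form (Theorem \ref{thm;pointwise}).
Then, we apply the Gauss-Bonnet formula, or the theorem of
Besson, Courtois and Gallot \cite{BCG}.

\begin{rem}
The pointwise inequality rests on an isoperimetric inequality
for the Cheng-Yau equation.
In its proof, we combine a Pohozaev identity
with an affine isoperimetric inequality on each level set.
This scheme is due to Brandolini, Nitsch and Trombetti {\rm\cite{BNT}},
who applied it to other Monge-Amp\`ere equations.
Our results concern the Busemann volume.
We do not obtain the analogue of Theorem {\rm\ref{thm;volume}}
for the Holmes-Thompson volume.
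\end{rem}

The paper has two parts.
Part I (\S\ref{section;preliminary}--\ref{section;comparison})
is on the Pick zeros,
and Part II (\S\ref{section;isoperimetric}--\ref{section;volume})
is on the volume.
They share only \S\ref{section;preliminary},
where we collect what we need about affine spheres.
In \S\ref{section;comparison}, we study the barriers,
and we prove Theorems \ref{thm;annulus} and \ref{thm;fence}.
The uniqueness theorem of Cheng and Yau takes the place of
the uniqueness of harmonic metrics,
so that the proofs do not depend on the theory of harmonic bundles.
In \S\ref{section;isoperimetric}, we prove the isoperimetric inequality.
In \S\ref{section;volume}, we deduce Theorem \ref{thm;volume}
and a version for surfaces with punctures.

\part{}

\section{Preliminary}
\label{section;preliminary}

\subsection{Hyperbolic affine spheres}

\subsubsection{The potential}

Let $n\geq 2$.
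A domain in $\real\proj^n$ is called properly convex
if it is bounded and convex in some affine chart.

\begin{thm}[\cite{CY1}]
\label{thm;CY}
Let $\Omega\subset\real^n$ be a bounded convex domain.
There exists a unique concave function
$w=w_{\Omega}\in C^0(\Omegabar)\cap C^{\infty}(\Omega)$
such that
\begin{equation}
\label{eq;MA}
 \det(-D^2w)=w^{-n-2}
 \,\,\mbox{ and }\,\, w>0\,\,\mbox{ on }\Omega,
 \quad\quad
 w=0\,\,\mbox{ on }\del\Omega.
\end{equation}
\end{thm}

We call $w$ the potential of $\Omega$.
The matrix $-D^2w$ is positive definite.
Because the equation is elliptic and analytic,
$w$ is real analytic on $\Omega$.
The potential of the unit ball is
$w_{\infty}(x):=\sqrt{1-|x|^2}$.
For an invertible linear map $A$ and $b\in\real^n$,
the uniqueness implies
\begin{equation}
\label{eq;scaling}
 w_{A\Omega+b}(Ax+b)=|\det A|^{1/(n+1)}\,w_{\Omega}(x).
\end{equation}

\subsubsection{The Blaschke metric and the cubic form}
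\label{subsection;facts}

We set
\[
 F(x):=w(x)^{-1}(x,1)\in\real^{n+1},
 \quad\quad
 F^{\ast}(x):=\bigl(\nabla w(x),\,w(x)-x\cdot\nabla w(x)\bigr).
\]
The image of $F$ is the hyperbolic affine sphere
asymptotic to the cone over $\Omega$.
The linear form $F^{\ast}(x)$ is $1$ on $F(x)$,
and it vanishes on the tangent space there.
We denote partial derivatives by subscripts. We have
\[
 F_{ij}=-w^{-1}(w_iF_j+w_jF_i)-w^{-1}w_{ij}F.
\]
The first term defines a connection $\nabla^F$ on $\Omega$.
The second defines the Blaschke metric $h$.
The tensor $C:=\nabla^Fh$ is the cubic form.
Direct differentiation gives
\begin{equation}
\label{eq;hC}
 h_{ij}=-\frac{w_{ij}}{w},
 \quad\quad
 C_{ijl}=-\frac{(w^2)_{ijl}}{2w^2}.
\end{equation}
By (\ref{eq;MA}), the volume density of $h$ is
\begin{equation}
\label{eq;density}
 \sqrt{\det h}=w^{-n-1}=\det(F_1,\ldots,F_n,F).
\end{equation}
We shall use the following standard facts
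(\cite{Calabi}, \cite{CY2}, \cite{Gigena}; see \cite{Loftin-survey}).
\begin{description}
\item[(A1)]
 The affine sphere depends only on the cone
 and on the volume element of $\real^{n+1}$.
 That is, it is given by the formula for $F$
 in every system of linear coordinates of determinant $\pm1$
 in which the section $\{x_{n+1}=1\}$ of the cone
 is bounded and generates the cone.
 The tensors $h$ and $C$ are projective invariants of $\Omega$.
\item[(A2)]
 The metric $h$ is complete, and $\Ric(h)\geq-(n-1)h$.
\item[(A3)]
 The image of $F^{\ast}$ is the affine sphere of the dual cone.
\end{description}

\subsubsection{Normal charts}
\label{subsection;normal}

\begin{df}
A bounded convex domain $\Omega\subset\real^n$ containing $0$
is called normal, if its potential satisfies
$w(0)=1$, $\nabla w(0)=0$ and $D^2w(0)=-I$.
A normal chart of a properly convex domain at a point $p$
is an affine chart with origin $p$ in which the domain is normal.
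\end{df}

\begin{lem}
There exists a normal chart at every point $p\in\Omega$.
\end{lem}
\pf
Let $e_1,\ldots,e_n$ be the image by $dF$
of an $h$-orthonormal base at $p$, and let $e_{n+1}:=F(p)$.
This base has determinant $\pm1$ by (\ref{eq;density}).
Its last coordinate function is $F^{\ast}(p)$.
For $y\in\Omegabar$, its value on $(y,1)$ is
$w(p)+\nabla w(p)\cdot(y-p)$,
which is positive because $w$ is strictly concave.
Hence, $\Omega$ is bounded in the new chart, and (A1) applies.
In the new coordinates, the affine sphere passes through $(0,1)$
with horizontal tangent space, and $h$ is the standard metric there.
These are the required conditions.
\hfill\qed

\vspace{.1in}

If $\Omega$ is normal, so is its image by any orthogonal transformation.
We put
$\Omega^{\ast}:=\{y\,|\,1+x\cdot y>0\,\,(\forall x\in\Omegabar)\}$.
If $\Omega$ is normal, we have $F^{\ast}(0)=(0,1)$.
Hence, (A3) gives
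\begin{equation}
\label{eq;dual}
 w_{\Omega^{\ast}}(0)=1.
\end{equation}

\subsection{The Pick differential}

Let $n=2$. We orient $\Omega$,
and we regard it as a Riemann surface by $h$.
Then, $C$ is a non-zero constant multiple of
the real part of a holomorphic cubic differential $q$
(\cite{Labourie}, \cite{Loftin}).
We fix the constant so that the curvature of $h$ is
\begin{equation}
\label{eq;curvature}
 K_h=-1+|q|_h^2,
\end{equation}
which is the equation (\ref{eq;toda}).
Since $|C|_h$ is a constant multiple of $|q|_h$,
the tensor $C$ and the differential $q$
have the same order of vanishing at each point.

\section{Comparison with Toda-like harmonic bundles}
\label{section;comparison}

In this section, $n=2$.
We write $\zeta=x_1+\sqrt{-1}x_2$.

\subsection{The difference of two potentials}

\subsubsection{Around the origin}

\begin{lem}
\label{lem;leading}
Let $w$ and $w'$ be the potentials of
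normal domains $\Omega\neq\Omega'$.
There exist $m\geq 3$ and $a\in\cnum^{\ast}$ such that
\[
 w-w'=\Re(a\zeta^m)+O(|x|^{m+1}).
\]
\end{lem}
\pf
We put $v:=w-w'$ and $U:=\Omega\cap\Omega'$.
Suppose that $v$ vanishes near $0$.
Then, it vanishes on $\Ubar$ by analyticity.
At a point of $\del U$, one of $w$ and $w'$ is zero, hence both are.
So, $\del U\subset\del\Omega\cap\del\Omega'$,
which contradicts $\Omega\neq\Omega'$.

Let $v_m$ be the lowest homogeneous term of $v$, of degree $m$.
We have $m\geq 3$, because the domains are normal.
Since $D^2w'=-I+O(|x|)$ and $2(m-2)\geq m-1$, we obtain
\[
 \det D^2w-\det D^2w'
 =\tr\bigl(\cof(D^2w')\,D^2v\bigr)+\det D^2v
 =-(\del_1^2+\del_2^2)v_m+O(|x|^{m-1}).
\]
By (\ref{eq;MA}), the left hand side is
$w^{-4}-(w')^{-4}=O(|x|^m)$.
Therefore, $v_m$ is harmonic.
\hfill\qed

\begin{lem}
\label{lem;order}
Let $\Omega$ be normal.
Then, $q$ vanishes at $0$ to order at least $k$
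if and only if $w-w_{\infty}=O(|x|^{k+3})$.
\end{lem}
\pf
If $\Omega$ is the unit disc, both conditions hold for all $k$.
Otherwise, Lemma \ref{lem;leading} gives
$w-w_{\infty}=\Re(a\zeta^m)+O(|x|^{m+1})$ with $a\neq 0$.
Hence,
\[
 w^2=1-|x|^2+2\Re(a\zeta^m)+O(|x|^{m+1}).
\]
By (\ref{eq;hC}), $C$ vanishes at $0$ exactly to order $m-3$.
\hfill\qed

\subsubsection{Up to the boundary}

We keep the notation $U=\Omega\cap\Omega'$ and $v=w-w'$.

\begin{lem}
\label{lem;maximum}
The function $v$ has neither a positive local maximum
nor a negative local minimum in $U$.
If $b\in\del U$ and $v(b)>0$, then $b\in\Omega\cap\del\Omega'$.
If $b\in\del U$ and $v(b)<0$, then $b\in\del\Omega\cap\Omega'$.
\end{lem}
\pf
At a local maximum of $v$, we have $-D^2w\geq-D^2w'>0$.
Taking determinants, we obtain $w^{-4}\geq(w')^{-4}$, i.e., $v\leq 0$.
If $b\in\del U$ and $v(b)>0$, then $w(b)>0$.
So, $b\in\Omega$, and hence $b\in\del\Omega'$.
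For the other claims, we exchange $\Omega$ and $\Omega'$.
\hfill\qed

\begin{prop}
\label{prop;crossing}
Let $\Omega\neq\Omega'$ be normal, and let $m$ be
as in Lemma {\rm\ref{lem;leading}}.
There exist points $c_1,\ldots,c_{2m}$,
in cyclic order on $\del\Omega'$,
such that $c_j\in\Omega$ for even $j$,
and $c_j\notin\Omegabar$ for odd $j$.
\end{prop}
\pf
By Lemma \ref{lem;leading}, there are short segments
$I_1,\ldots,I_{2m}$ issuing from $0$, in cyclic order,
such that $(-1)^jv>0$ on $I_j\setminus\{0\}$.
Let $W_j$ be the connected component of
$\{x\in\Ubar\,|\,(-1)^jv(x)>0\}$
which contains $I_j\setminus\{0\}$.
It is open in the convex set $\Ubar$,
so any two of its points are joined in it by a polygonal path.
Note that $0\notin W_j$.
The maximum of $(-1)^jv$ on the closure of $W_j$ is positive,
and so it is attained in $W_j$.
By Lemma \ref{lem;maximum}, it is not attained in $U$.
Hence, $W_j$ meets $\del U$.

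Let us show that the sets $W_j$ are mutually distinct.
Suppose that $W_i=W_j$ with $i\neq j$.
Then, $i$ and $j$ have the same parity.
Take a simple polygonal path in $W_i$ from $I_i$ to $I_j$
which meets these segments only at its end points.
Closing it along $I_i$ and $I_j$,
we obtain a Jordan curve $J\subset W_i\cup\{0\}$,
which coincides with $I_i\cup I_j$ near $0$.
The domain bounded by $J$ is contained in $U$, by convexity.
Near $0$, it contains one of the two sectors between $I_i$ and $I_j$.
Each of these sectors contains a segment $I_l$ of the other parity.
Thus, $(-1)^{i+1}v$ is non-positive on $J$,
and positive at some point inside $J$.
This contradicts Lemma \ref{lem;maximum}.

We choose a simple arc $\gamma_j\subset W_j\cup\{0\}$
which leaves $0$ along $I_j$
and meets $\del U$ only at its end point $b_j$.
The arcs are disjoint except at $0$, and $\Ubar$ is a closed disc.
Hence, $b_1,\ldots,b_{2m}$ are in cyclic order on $\del U$.
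Let $c_j$ be the point where the ray from $0$ through $b_j$
meets $\del\Omega'$.
We apply Lemma \ref{lem;maximum}.
If $j$ is even, then $c_j=b_j\in\Omega$.
If $j$ is odd, then $b_j\in\del\Omega$,
and $c_j$ lies strictly beyond $b_j$.
So, $c_j\notin\Omegabar$.
\hfill\qed

\subsection{The barriers}

Let $N\geq 3$.
By (\ref{eq;scaling}), among the regular $N$-gons centered at $0$,
the condition $w(0)=1$ singles out exactly one circumradius.
We fix an open regular $N$-gon $P_N$ of that size.
For $\varphi\in\real$, let $P_N^{\varphi}$ be
its rotation by the angle $\varphi$,
and let $w_N^{\varphi}$ be the potential of $P_N^{\varphi}$.

\begin{prop}
\label{prop;barrier}
The following holds for every $\varphi$.
\begin{itemize}
\item
 $P_N^{\varphi}$ is normal, and
 $w_N^{\varphi}-w_{\infty}=O(|x|^N)$.
\item
 The inradius of $P_N^{\varphi}$ is $r_N=\sqrt{\cos(\pi/N)}$,
 and its circumradius is $r_N^{-1}$.
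\end{itemize}
\end{prop}
\pf
By the uniqueness in Theorem \ref{thm;CY},
$w_N^{\varphi}$ is invariant under the rotation by $2\pi/N$.
Since $N\geq 3$, its gradient at $0$ vanishes,
and its Hessian at $0$ is $-cI$ for some $c>0$.
The equation (\ref{eq;MA}) gives $c=1$.
Thus, $P_N^{\varphi}$ is normal.
The leading term $\Re(a\zeta^m)$ of $w_N^{\varphi}-w_{\infty}$
is also invariant under the rotation.
So, $m$ is a positive multiple of $N$.

Let $r$ and $R$ be the inradius and the circumradius.
The dual $(P_N^{\varphi})^{\ast}$ is a regular $N$-gon
centered at $0$, with circumradius $1/r$.
By (\ref{eq;dual}), its potential is $1$ at $0$.
Hence, $1/r=R$.
Together with $r=R\cos(\pi/N)$, it gives the second claim.
\hfill\qed

\begin{rem}
In the correspondence of {\rm\cite{DW}},
$P_N$ comes from $q=z^{N-3}dz^3$.
So, its harmonic bundle is Toda-like in the sense of {\rm\cite{Mochizuki}},
and the polygons $P_N^{\varphi}$ form its orbit under the circle action.
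The two symmetries in the proof are the counterparts of
the cyclic symmetry and of the symmetric pairing used there.
\end{rem}

\subsection{Proof of Theorem \ref{thm;annulus}}

Let $\Omega$ be normal,
and suppose that $q$ vanishes at $0$ to order at least $N-3$.
If $\Omega=P_N^{\varphi}$ for some $\varphi$,
the first alternative holds by Proposition \ref{prop;barrier}.
We assume that this is not the case.

\begin{lem}
\label{lem;edges}
For every $\varphi$, each side of $P_N^{\varphi}$ meets $\Omega$,
and no vertex of $P_N^{\varphi}$ lies in $\Omegabar$.
\end{lem}
\pf
By Lemma \ref{lem;order} and Proposition \ref{prop;barrier},
we have $w-w_N^{\varphi}=O(|x|^N)$.
We apply Proposition \ref{prop;crossing} to $\Omega'=P_N^{\varphi}$.
We obtain $2m$ points $c_j\in\del P_N^{\varphi}$ with $m\geq N$.
We call $c_j$ even or odd according to $j$.
Any arc of $\del P_N^{\varphi}$ joining two distinct even points
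contains an odd point, and so it is not contained in $\Omegabar$.

Since $\Omega$ is convex,
it follows that a closed side contains at most one even point.
There are $N$ sides and $m\geq N$ even points.
Hence, $m=N$, each side contains exactly one even point,
and no even point is a vertex.
This proves the first claim.
Let $e$ be a vertex, and let $c$ and $c'$ be
the even points on the two sides through $e$.
If $e\in\Omegabar$, the arc $[c,e]\cup[e,c']$ is contained in $\Omegabar$,
which is impossible.
\hfill\qed

\vspace{.1in}

Now, we let $\varphi$ vary.
The vertices of $P_N^{\varphi}$ sweep out the circle $|x|=r_N^{-1}$.
The connected set $\Omegabar$ contains $0$ and misses this circle.
Hence, $\Omegabar\subset\{|x|<r_N^{-1}\}$.

Every tangent line of the circle $|x|=r_N$
contains a side of some $P_N^{\varphi}$, and so it meets $\Omega$.
Suppose that $y\notin\Omega$ and $|y|\leq r_N$.
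There is a unit vector $\nu$ such that
$x\cdot\nu<y\cdot\nu\leq r_N$ for all $x\in\Omega$.
Then, the tangent line $x\cdot\nu=r_N$ misses $\Omega$,
which is a contradiction.
Hence, $\{|x|\leq r_N\}\subset\Omega$,
and Theorem \ref{thm;annulus} is proved.
\hfill\qed

\subsection{The Fence conjecture}

\begin{cor}
\label{cor;angle}
In the situation of Theorem {\rm\ref{thm;annulus}},
a segment contained in $\del\Omega$
subtends an angle at most $2\pi/N$ at the origin.
The inequality is strict unless $\Omega=P_N^{\varphi}$ for some $\varphi$.
\end{cor}
\pf
The line through the segment does not meet $\Omega$,
so its distance $\delta$ from $0$ is at least $r_N$.
The segment lies in the disc $|x|\leq r_N^{-1}$.
Hence, the angle is at most
$2\arccos(\delta r_N)\leq 2\arccos(r_N^2)=2\pi/N$.
In the second alternative of Theorem \ref{thm;annulus},
we have $\delta>r_N$.
\hfill\qed

\vspace{.1in}

We obtain the following statement,
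by which a zero of higher order lies behind a deeper fence.

\begin{thm}
\label{thm;deep}
Let $P$ be a convex polygon,
and let $p$ be a Pick zero of order at least $k\geq 1$.
Let $P'$ be the closed polygon bounded by
$j$ consecutive sides of $P$ and a diagonal, where $2j\leq k+3$.
If $p\in P'$, then $2j=k+3$,
and a projective transformation takes $P$ to the regular $(k+3)$-gon
and $p$ to its center.
\end{thm}
\pf
The condition $p\in P'$ is projectively invariant,
so we may work in a normal chart at $p$.
If $p\in P'$, the angles subtended at $p$ by the $j$ sides
add up to at least $\pi$.
By Corollary \ref{cor;angle} with $N=k+3$,
their sum is at most $2\pi j/N\leq\pi$.
Thus, both inequalities are equalities.
We obtain $2j=N$, and $P=P_N^{\varphi}$ for some $\varphi$.
\hfill\qed

\paragraph{Proof of Theorem \ref{thm;fence}}
We apply Theorem \ref{thm;deep} with $k=1$ and $j=2$.
If a Pick zero lies in a closed triangle spanned by
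three consecutive vertices,
then $P$ is a quadrilateral,
and the zero is the intersection of the diagonals.
This proves the first claim.
A convex quadrilateral is covered by such triangles,
so it has no other Pick zero.
It is projectively equivalent to $P_4$,
whose center is a zero by
Lemma \ref{lem;order} and Proposition \ref{prop;barrier}.
\hfill\qed

\part{}

\section{Comparison with the hyperboloid}
\label{section;isoperimetric}

\subsection{Statement}

Let $n\geq 2$.
We denote the Lebesgue measure of $A\subset\real^n$ by $|A|$,
and that of the unit ball by $\omega$.

\begin{thm}
\label{thm;isoperimetric}
For any bounded convex domain $\Omega\subset\real^n$, we have
\[
 |\Omega|\leq\omega\cdot\bigl(\max w_{\Omega}\bigr)^{n+1}.
\]
Equality holds if and only if $\Omega$ is an ellipsoid.
\end{thm}

For example, Proposition \ref{prop;barrier} gives
$|P_N|=N\sin(\pi/N)$, which increases to $\pi$.

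By (\ref{eq;scaling}), the ratio of the two sides
is invariant under affine transformations.
In particular, equality holds for ellipsoids.
For the rest of the proof, we may assume that $\max w=w(0)=1$.

We recall the Blaschke-Santal\'o inequality \cite{Schneider}.
Let $K\subset\real^n$ be a convex body with support function $\sigma$.
There exists an interior point $a$ of $K$ such that
\begin{equation}
\label{eq;santalo}
 |K|\cdot\frac{1}{n}\int_{S^{n-1}}
 \bigl(\sigma(\nu)-a\cdot\nu\bigr)^{-n}d\nu\leq\omega^2,
\end{equation}
and the inequality is strict unless $K$ is an ellipsoid.

\subsection{Level sets}

\subsubsection{Two identities}

For $0<s<1$, we set $\Omega_s:=\{w>s\}$ and
\[
 V(s):=|\Omega_s|,
 \quad\quad
 G(s):=\int_{\Omega_s}w^{-n-2}dx,
 \quad\quad
 H(s):=s^{-n-2}V(s)-G(s).
\]
They are positive.
We fix $s$, and we put $u:=-w$.
Since $D^2u>0$, the boundary of $\Omega_s$ is smooth
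and has positive curvature.
For $\nu\in S^{n-1}$, let $x(\nu)\in\del\Omega_s$ be
the point with outer normal $\nu$.
We set
\[
 \sigma(\nu):=x(\nu)\cdot\nu,
 \quad\quad
 \rho(\nu):=\bigl|\nabla u(x(\nu))\bigr|.
\]
Then, $\sigma$ is the support function of $\Omega_s$,
and $\nabla u(x(\nu))=\rho(\nu)\nu$.
The map $\nabla u$ is a diffeomorphism from $\Omega_s$ onto
$E:=\{t\nu\,|\,0\leq t<\rho(\nu)\}$,
and its Jacobian is $w^{-n-2}$.
In particular,
\begin{equation}
\label{eq;G}
 \int_{S^{n-1}}\rho^n\,d\nu=n|E|=nG.
\end{equation}

\begin{lem}
\label{lem;pohozaev}
We have
\[
 \int_{S^{n-1}}\rho^{n+1}\,\nu\,d\nu=0,
 \quad\quad
 \int_{S^{n-1}}\sigma\rho^{n+1}\,d\nu=nsH.
\]
\end{lem}
\pf
We use $\nabla(w^{-n-1})=(n+1)w^{-n-2}\nabla u$.
The first integral is
\[
 (n+1)\int_Ey\,dy
 =(n+1)\int_{\Omega_s}w^{-n-2}\,\nabla u\,dx
 =\int_{\Omega_s}\nabla(w^{-n-1})\,dx.
\]
It vanishes, because $w$ is constant on $\del\Omega_s$.

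Let $\phi$ be the Legendre transform of $u$.
At $y=\nabla u(x)$, we have
$\phi(y)=x\cdot\nabla u(x)+w(x)$ and $\nabla\phi(y)=x$.
On $\del E$, we have $\phi(\rho\nu)=\sigma\rho+s$.
By integration in polar coordinates,
\begin{align*}
 \int_{S^{n-1}}(\sigma\rho+s)\rho^n\,d\nu
 &=\int_E(n\phi+y\cdot\nabla\phi)\,dy
 =\int_{\Omega_s}\bigl((n+1)\,x\cdot\nabla u+nw\bigr)w^{-n-2}dx\\
 &=\int_{\Omega_s}\divg\bigl(w^{-n-1}x\bigr)\,dx
 =ns^{-n-1}V.
\end{align*}
The second identity follows from this and (\ref{eq;G}).
\hfill\qed

\subsubsection{An inequality on each level set}

\begin{lem}
\label{lem;level}
We have $G^{n+1}V\leq\omega^2(sH)^n$.
If equality holds, $\Omega_s$ is an ellipsoid.
\end{lem}
\pf
Let $a$ be as in (\ref{eq;santalo}) for the closure of $\Omega_s$,
and put $\sigma_a:=\sigma-a\cdot\nu>0$.
By Lemma \ref{lem;pohozaev},
we have $\int\sigma_a\rho^{n+1}d\nu=nsH$.
By (\ref{eq;G}), H\"older's inequality and (\ref{eq;santalo}),
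\[
 (nG)^{n+1}
 \leq\Bigl(\int_{S^{n-1}}\sigma_a\rho^{n+1}d\nu\Bigr)^{n}
 \int_{S^{n-1}}\sigma_a^{-n}d\nu
 \leq(nsH)^n\cdot\frac{n\omega^2}{V}.
\]
The last inequality is strict unless $\Omega_s$ is an ellipsoid.
\hfill\qed

\subsection{The differential inequality}

We have
\[
 H(s)=\int_{\Omega_s}\bigl(s^{-n-2}-w^{-n-2}\bigr)dx
 =(n+2)\int_s^1t^{-n-3}V(t)\,dt,
\]
and $V$ is continuous.
We use the variable $\tau:=s^{-2}\in\,]1,\infty[$,
and a prime denotes $d/d\tau$.
We define $Y(\tau)>0$ by $H=\omega Y^{(n+2)/2}$.
It is of class $C^1$, and it tends to $0$ as $\tau\to 1$.
Since $H'=\frac{n+2}{2}s^{-n}V$, we obtain
\begin{equation}
\label{eq;VG}
 s^{-n}V=\omega Y^{n/2}Y',
 \quad\quad
 G=\omega Y^{n/2}Z,
 \quad\quad
 Z:=\tau Y'-Y.
\end{equation}
In particular, $Y'>0$ and $Z>0$.
Lemma \ref{lem;level} now reads
\begin{equation}
\label{eq;ode}
 Z^{n+1}Y'\leq 1.
\end{equation}
For the unit ball, we have $Y=\tau-1$.

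\begin{lem}
\label{lem;ode}
We have $Y\leq\tau-1$ and $Y'\leq 1$.
If $Y/\tau\to 1$ as $\tau\to\infty$, then $Y=\tau-1$ identically.
\end{lem}
\pf
We set $Q:=(Y+1)/\tau>0$, which tends to $1$ as $\tau\to1$.
We have
\[
 \tau^2Q'=Z-1,
 \quad\quad
 Y'=Q+\frac{Z-1}{\tau}.
\]
At a point where $Z>1$, we have $Y'>Q$,
and (\ref{eq;ode}) gives $Z<Z^{n+1}<1/Q$.
Therefore,
\begin{equation}
\label{eq;Z}
 Z\leq\max(1,1/Q)
\end{equation}
holds everywhere.
In particular, $Q'\leq 0$ wherever $Q\geq 1$.
Because $Q$ starts from $1$, we obtain $Q\leq 1$,
i.e., $Y\leq\tau-1$.
If $Y'>1$ at some point, then $Z>\tau-Y\geq 1$ there,
which contradicts (\ref{eq;ode}).

By (\ref{eq;Z}) and $Q\leq 1$, we have $Z\leq 1/Q$. Hence,
\[
 (Q^2)'=\frac{2Q(Z-1)}{\tau^2}
 \leq\frac{2(1-Q)}{\tau^2}\leq\frac{2(1-Q^2)}{\tau^2}.
\]
It means that the non-negative function
$(1-Q^2)e^{-2/\tau}$ is non-decreasing.
If $Y/\tau\to1$, this function tends to $0$,
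and so it vanishes identically.
\hfill\qed

\subsection{End of the proof of Theorem \ref{thm;isoperimetric}}

By (\ref{eq;VG}) and Lemma \ref{lem;ode},
\begin{equation}
\label{eq;final}
 V(s)=\omega\,(Y/\tau)^{n/2}\,Y'
 \leq\omega\,(Y/\tau)^{n/2}
 \leq\omega\,(1-s^2)^{n/2}.
\end{equation}
Letting $s\to 0$, we obtain $|\Omega|\leq\omega$.
Suppose that $|\Omega|=\omega$.
Then, (\ref{eq;final}) shows that $Y/\tau\to 1$,
and Lemma \ref{lem;ode} gives $Y=\tau-1$.
So, equality holds in (\ref{eq;ode}) for all $\tau$.
By Lemma \ref{lem;level}, every $\Omega_s$ is an ellipsoid.
The bounded domain $\Omega$ is their increasing union,
and hence it is an ellipsoid.
\hfill\qed

\section{Hilbert volume}
\label{section;volume}

\subsection{The pointwise inequality}

Let $\Omega\subset\real\proj^n$ be properly convex.
We take an affine chart in which $\Omega$ is bounded.
For $p\in\Omega$ and a unit vector $\xi$,
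let $R(\xi)$ be the distance from $p$ to $\del\Omega$
in the direction $\xi$.
The Hilbert norm of $\xi$ at $p$ is
$\bigl(R(\xi)^{-1}+R(-\xi)^{-1}\bigr)/2$.
Let $B_p$ be the unit ball of this norm.
The Hilbert volume form is
\[
 \mu_H:=\frac{\omega}{|B_p|}\,dp.
\]
It is continuous and projectively invariant.
Let $\mu_B$ be the volume form of the Blaschke metric.
If $\Omega$ is an ellipsoid, both are
the volume form of the metric of curvature $-1$.

\begin{thm}
\label{thm;pointwise}
We have $\mu_H\geq\mu_B$ at every point of $\Omega$.
If equality holds at one point, $\Omega$ is an ellipsoid.
\end{thm}
\pf
We work in a normal chart at the given point.
By (\ref{eq;density}), the density of $\mu_B$ at $0$ is $1$.
The radial function of $B_0$ is the harmonic mean of
$R(\xi)$ and $R(-\xi)$,
which does not exceed their power mean of exponent $n$.
Hence,
\[
 |B_0|\leq\frac{1}{n}\int_{S^{n-1}}
 \frac{R(\xi)^n+R(-\xi)^n}{2}\,d\xi=|\Omega|.
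\]
The concave function $w$ has a critical point at $0$,
so $\max w=w(0)=1$.
Theorem \ref{thm;isoperimetric} gives $|\Omega|\leq\omega$.
Thus, the density of $\mu_H$ at $0$ is at least $1$.
If it is $1$, then $|\Omega|=\omega$, and $\Omega$ is an ellipsoid.
\hfill\qed

\vspace{.1in}

A convex projective manifold is a quotient $M=\Omega/\Gamma$
by a group of projective automorphisms of $\Omega$
acting freely and properly discontinuously.
The metric $h$ and the forms $\mu_H$ and $\mu_B$ descend to $M$.
Theorem \ref{thm;pointwise} gives
\begin{equation}
\label{eq;global}
 \Vol_H(M)\geq\Vol(M,h).
\end{equation}
If the right hand side is finite,
the inequality is strict unless $\Omega$ is an ellipsoid.

\subsection{Surfaces}

\begin{thm}
\label{thm;surface}
Let $M=\Omega/\Gamma$ be a convex projective surface
of finite topological type with $\chi(M)<0$.
Then,
\[
 \Vol_H(M)\geq 2\pi|\chi(M)|+\int_M|q|_h^2\,\mu_B.
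\]
We have $\Vol_H(M)=2\pi|\chi(M)|$ if and only if
$M$ is a hyperbolic surface of finite area.
\end{thm}
\pf
We may assume that $M$ is oriented, by passing to a double cover.
We may also assume that $\Vol_H(M)$ is finite.
By (A2) and (\ref{eq;global}),
$h$ is a complete metric of finite area with $K_h\geq-1$.
So, its total curvature exists.
By a theorem of Huber \cite{Huber},
a complete surface of finite topological type and finite area,
whose total curvature exists, satisfies the Gauss-Bonnet formula.
By (\ref{eq;curvature}), we obtain
\[
 \Vol(M,h)=2\pi|\chi(M)|+\int_M|q|_h^2\,\mu_B.
\]
The claims follow from (\ref{eq;global}) and its equality case.
\hfill\qed

\subsection{Higher dimension}

Let $M$ and $M_0$ be closed connected oriented manifolds
of the same dimension $n\geq 3$, where $M_0$ is hyperbolic.
For a Riemannian metric $g$ on $M$, let $\ent(g)$ be
the exponential growth rate of the volume of balls
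in the universal cover.
The theorem of Besson, Courtois and Gallot \cite{BCG} states that
\begin{equation}
\label{eq;BCG}
 \ent(g)^n\,\Vol(M,g)\geq|\deg f|\,(n-1)^n\,\Vol(M_0)
\end{equation}
for every continuous map $f:M\to M_0$.

\begin{thm}
\label{thm;degree}
Suppose that $M=\Omega/\Gamma$ is convex projective.
For every continuous map $f:M\to M_0$, we have
$\Vol_H(M)\geq|\deg f|\Vol(M_0)$.
If equality holds, $\Omega$ is an ellipsoid.
\end{thm}
\pf
By (A2) and Bishop's volume comparison, we have $\ent(h)\leq n-1$.
Hence, (\ref{eq;BCG}) gives $\Vol(M,h)\geq|\deg f|\Vol(M_0)$.
It remains to apply (\ref{eq;global}) and its equality case.
\hfill\qed

\paragraph{Proof of Theorem \ref{thm;volume}}
A homotopy equivalence lifts to the orientation covers,
so we may assume that $M$ and $M_0$ are oriented.
For $n=2$, we have $\Vol(M_0)=2\pi|\chi(M)|$,
and the claim is contained in Theorem \ref{thm;surface}.
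For $n\geq 3$, we apply Theorem \ref{thm;degree}
to a homotopy equivalence.
It gives the inequality, and it shows that equality
forces $\Omega$ to be an ellipsoid.
Conversely, if $\Omega$ is an ellipsoid, then $M$ is hyperbolic,
and it is isometric to $M_0$ by Mostow's rigidity theorem.
\hfill\qed

\end{document}
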